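\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wM}{\widetilde M}

\begin{document}
\title[Hyperbolic sets that are 3-manifolds]{Projective planes, expansivity, and the 3-manifolds that are hyperbolic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hirsch asked for a description of the topology of hyperbolic sets. We determine all closed 3-manifolds, orientable or not, that occur: they are $\T^3$ and the connected sums of at least two tori and any number of $S^2$-bundles over the circle. No smoothness is assumed, and the same list describes the closed 3-manifolds with an expansive homeomorphism. Each of them is a hyperbolic hypersurface in a 4-manifold.

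The non-orientable case rests on a new obstruction: a two-sided projective plane is incompatible with expansivity. Hence the tori quotiented by involutions in the theorem of Fisher and Rodriguez Hertz never occur.
\end{abstract}
\maketitle

\section{Introduction}

Which closed manifolds are hyperbolic sets? The question goes back to Hirsch \cite{hirsch}. Ma\~n\'e \cite{mane} showed that the diffeomorphisms induced on smoothly embedded ones are exactly the \emph{quasi-Anosov} diffeomorphisms, those for which every nonzero tangent vector has an unbounded orbit. Franks and Robinson \cite{FR} found one on $\T^3\#\T^3$. Fisher and Rodriguez Hertz \cite{FRH} then obtained a necessary condition in dimension three: a smooth orientable example is a connected sum of $k\ge1$ tori and $r\ge 0$ copies of $S^2\times S^1$. In the non-orientable case their statement allows tori quotiented by involutions.

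We give a necessary and sufficient condition, assuming neither orientability nor smoothness. By a \emph{handle} we mean either of the two $S^2$-bundles over $S^1$.

\begin{teo}\label{main}
For a closed connected 3-manifold $M$ the following are equivalent.
\begin{enumerate}
\item $M$ admits an expansive homeomorphism.
\item $M$ is homeomorphic to a hyperbolic set of a diffeomorphism.
\item $M$ admits a quasi-Anosov diffeomorphism.
\item $M\times\{0\}$ is a hyperbolic set of a $C^\infty$ diffeomorphism of $M\times S^1$.
\item Either $M=\T^3$, or
$$M=T_1\#\dots\#T_k\#H_1\#\dots\#H_r$$
with $k\geq2$ tori $T_i=\T^3$ and $r\ge0$ handles $H_j$.
\end{enumerate}
\end{teo}

For $M\ne\T^3$ the ambient dimension in (4) is the least possible, since $\T^3$ is the only closed 3-manifold with an Anosov diffeomorphism. The main difficulty in Theorem \ref{main} is the following statement.

\begin{teo}\label{rp2}
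A closed 3-manifold containing a two-sided projective plane admits no expansive homeomorphism.
\end{teo}

This cannot be detected in the orientation cover. Remove from $\T^3$ small balls around the eight fixed points of $-I$, divide by $-I$, and double the result along its boundary. This manifold has no expansive homeomorphism. Its orientation cover is the sum of two tori and seven handles, and carries a quasi-Anosov diffeomorphism.

The non-orientable part of \cite{FRH} must therefore be amended in two ways. Twisted handles do occur, and nontrivial involutions do not. In particular, the example described there after Medvedev and Zhuzhoma \cite{MZ} cannot be made quasi-Anosov by any gluing. Axiom A diffeomorphisms with non-orientable two-dimensional attractors do exist \cite{MZ,BPY}; they are not expansive.

Let us place this among the results on expansive homeomorphisms. On surfaces these were classified by Hiraide \cite{hiraide} and Lewowicz \cite{lewowicz}. In dimension three, Vieitez \cite{V1,V2} proved that $M=\T^3$ if the topologically hyperbolic periodic points are dense, or if the map is $C^{1+\alpha}$ and has no wandering points. Artigue, Brum and Potrie \cite{ABP} extended the first result to codimension one in higher dimensions. In general local stable sets need not be locally connected \cite{artigue}, and that paper lists even the case of $S^3$ as open.

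Our use of separation properties descends from \cite{hiraide,lewowicz,V1,ABP}. Associated boundary leaves, characteristic spheres and the completion of an attractor to a torus come from the smooth theory of Plykin \cite{plykin} and Grines and Zhuzhoma \cite{GZ}. The examples use the twisting idea of \cite{FR}.

In \S\ref{s.walls} and \S\ref{s.lam} we show that the separating unstable and stable sets form two laminations by planes. Smith theory shows that the points outside their basins are homologically invisible. This gives the prime decomposition under an extra hypothesis in \S\ref{s.prime}. The hypothesis is removed in \S\ref{s.rp2}, by an intersection count in the symmetric square of the universal cover. The examples are in \S\ref{s.ex}.

\section{Basic definitions}

Until \S\ref{s.ex}, $M$ is a closed connected Riemannian 3-manifold and $f:M\to M$ is an \emph{expansive} homeomorphism: there is $\kappa>0$ such that $d(f^nx,f^ny)\le\kappa$ for all $n\in\Z$ implies $x=y$. We freely replace $f$ by a power. Every statement has a counterpart for $f^{-1}$, with $s$ and $u$ exchanged.

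Points $x,y$ are \emph{$s$-related}, written $x\sim_sy$, if $d(f^nx,f^ny)\le\kappa$ for all $n\ge0$. Using $n\le0$ we define $x\sim_u y$. Both relations are closed. A set is \emph{stable} (\emph{unstable}) if its points are pairwise $s$-related ($u$-related). A stable and an unstable set share at most one point. Compactness gives:
\begin{enumerate}
\item[(E1)] $d(f^nx,f^ny)\to0$ as $n\to+\infty$, uniformly over the pairs $x\sim_sy$.
\item[(E2)] For each $\eta>0$ there is $\delta>0$ such that, if $d(f^kx,f^ky)$ is at most $\kappa$ for $0\le k\le n$ and at most $\delta$ for $k=0,n$, then it is at most $\eta$ for $0\le k\le n$.
\end{enumerate}
Fix $\rho>0$ such that $\delta=10\rho$ works for $\eta=\kappa/2$ and is less than the convexity radius. On sets of diameter at most $10\rho$, where all our local arguments take place, $\sim_s$ and $\sim_u$ are equivalence relations. There, the projection along $\sim_s$ to a compact unstable set is continuous and has closed domain. For small $\rho$ we also have the following theorem of Lewowicz and Hiraide, valid on closed manifolds of any positive dimension \cite{hiraide,lewowicz}:
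\begin{enumerate}
\item[(E3)] Each $x$ lies in a stable continuum, and in an unstable continuum, reaching distance $10\rho$ from $x$.
\end{enumerate}
So stable sets are nowhere dense and have dimension at most two.

Let $R^s=\{(x,y):d(f^nx,f^ny)\to0\text{ as }n\to+\infty\}$. It is the union of the iterates of $\{x\sim_sy,\ d(x,y)<10\rho\}$. We declare these to be open, each with its topology as a subset of $M\times M$; this is consistent by (E2). Then $R^s$ is locally compact, metrizable and finite-dimensional. Its fibres over $M$ are the \emph{stable leaves} $W^s(x)$, which always carry this topology. Compact subsets of a leaf shrink uniformly under iteration. By (E3), a leaf has no nonempty compact open subset. We put $W^s(E)=\bigcup_{x\in E}W^s(x)$, and define $R^u$, $W^u$ likewise. Leaves lift homeomorphically to the universal cover $\wM$.

Coefficients are in $\F$. We write $H^*_c$ for \v Cech cohomology with compact supports, and $H^{BM}_*$ for its dual, Borel--Moore homology. Alexander duality reads $H_k(V,V\setminus F)\cong H_c^{n-k}(F)$, for $F$ closed in an $n$-manifold $V$. We need two further known results.

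\begin{teo}[Smith; see \cite{bredon}, II.19]\label{smith}
Let an involution act on a finite-dimensional locally compact metrizable space $Y$ with $H_c^*(Y)=0$. Then $H^*_c$ vanishes for the fixed set and for the quotient.
\end{teo}

\begin{teo}[Rosenberg, Imanishi, Gabai; see \cite{imanishi,li}]\label{planes}
If a closed connected 3-manifold $Q$ has a $C^0$ foliation by planes, then the leaf space in the universal cover is a line, and $\pi_1(Q)\cong\Z^3$.
\end{teo}

The leaves may be assumed smooth by \cite{calegari}. Orientability assumptions are immaterial: after applying the theorem to a finite cover, $\pi_1(Q)$ acts freely on a line, so it is torsion-free abelian by H\"older's theorem.

\section{Separating unstable sets}\label{s.walls}

Let $B$ be an open ball of radius at most $5\rho$ and $W$ a relatively closed unstable subset. By duality, a class in $H_2^{BM}(W)$ is a locally constant two-colouring of $B\setminus W$, up to exchanging the colours. Its support $Z$ is the set of points adherent to both colours. We call a nonzero class a \emph{wall} in $B$, and denote it by its support. The colouring splits $B\setminus Z$ into two open \emph{sides} $A^\pm$, each with frontier $Z$ in $B$.

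A nonempty open and closed subset of a wall is a wall. So is a nonempty relatively closed unstable surface. Borel--Moore classes restrict to open subsets, so (E1) gives:
\begin{enumerate}
\item[(W)] If $Z$ is a wall in $B(x,r)$ through $x$ and $n\ge N(r)$, then an open part of $f^nZ$ is a wall in $B(f^nx,5\rho)$ through $f^nx$.
\end{enumerate}

\begin{lema}\label{cross}
Let $Z$ be a wall in $B$, $A$ one of its sides, $x\in Z$ and $\ol B(x,r)\subset B$. Some stable continuum in $A\cup\{x\}$ joins $x$ to $\partial B(x,r)$.
\end{lema}

\begin{proof}
Let $F=\{y\in\ol A\cap\ol B(x,r):y\sim_sx\}\subset A\cup\{x\}$. Suppose that the component $C$ of $x$ in $F$ misses $\partial B(x,r)$. Then every $y\in\ol A$ near $C$ is $s$-related to a point $\pi(y)\in Z\cap\ol B(x,r)$. Otherwise (E3) would give stable continua in $A$ converging to a continuum in $F$ that joins $C$ to $\partial B(x,r)$.

Choose a small open $V\supset C$ with $\partial V\cap F=\emptyset$, and extend $\pi$ continuously to $\ol V$ by the identity outside $\ol A$. As $x\notin\pi(\partial V)$, the degree of $\pi|_V$ is the same over all points near $x$. But it is $0$ over points of $A$ and $1$ over points of the other side.
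\end{proof}

\begin{lema}\label{compact}
Let $Z_n$ be walls in $B$ meeting a fixed compact subset. A subsequence converges to a wall $Z$, in the sense that $Z=\lim Z_n$ in $B$ and each compact subset of $A^\pm$ lies in $A_n^\pm$ for large $n$. Moreover:
\begin{enumerate}
\item[(a)] Given a compact $C\subset B$ and $\eta>0$, for large $n$ each point of $Z\cap C$ is $s$-related to a point of $Z_n$ within distance $\eta$, and each point of $Z_n\cap C$ to a point of $Z$ within distance $\eta$.
\item[(b)] If $x\in Z$ and $\ol B(x,r)\subset B$, then for large $n$ and $y$ near $x$, the points of $\partial B(x,r)$ that are $s$-related to $y$ have the same colour for $Z_n$ as for $Z$.
\end{enumerate}
\end{lema}

\begin{proof}
Let the closures of $A_n^\pm$ converge to $F^\pm$. These sets cover $B$, and $Z=F^+\cap F^-=\lim Z_n$ is unstable and nonempty. Put $A^\pm=B\setminus F^\mp$.

Let $z_n\in Z_n$ tend to $z\in Z$. The two continua of a small fixed radius given by Lemma \ref{cross} at $z_n$ subconverge to stable continua in $F^+$ and $F^-$, which meet $Z$ only at $z$. So $z$ is adherent to both $A^\pm$, and $Z$ is a wall. Also, for large $n$ the union of the two continua at $z_n$ meets $A^+$ and $A^-$, and hence $Z$. In the same way, if $z_n\in Z$ tend to $z$, the continua for $Z$ at $z_n$ eventually meet $Z_n$. This proves (a). For (b), the points of $\partial B(x,r)$ that are $s$-related to $x$ form a compact set disjoint from $Z$.
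\end{proof}

The open and closed subsets of a wall have only finitely many traces on a given compact set, since by (a) the traces of a convergent sequence of them are eventually constant. Hence the components of a wall are open in it, and are walls.

A point $x$ on a wall is \emph{regular} if only one germ of wall passes through it, and every point near $x$ is $s$-related to a point of that wall. Otherwise it is \emph{singular}. Both notions are invariant under $f$.

\begin{prop}\label{finite}
There are finitely many singular points.
\end{prop}

\begin{proof}
Suppose that every sequence in a set $E$ has two $u$-related terms. Then $E$ is covered by finitely many unstable sets, say $k$. At most $k$ points have all their large iterates in $E$: among $k+1$ such points, two have $u$-related $n$th iterates for infinitely many $n>0$, and they coincide by (E1). By (W), it suffices to check the hypothesis for the following two sets.

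Let $E_1$ be the set of $x$ lying on two walls in $B(x,2\rho)$ with distinct germs at $x$. These walls define four colours, of which at least three accumulate at $x$. Each of the three, against the rest, defines a wall. So there are three stable continua from $x$ to $\partial B(x,\rho)$, each of a single colour away from $x$, and the three colours differ. Take a sequence $x_n\in E_1$ along which the points, the walls and the three endpoints converge. For large $m\ne n$, the endpoints for $x_n$ have three different colours for the walls at $x_m$. If $x_n\not\sim_ux_m$, these walls meet the union of the continua at $x_n$ in at most one point, which is not $x_n$. Then two endpoints have the same colour, a contradiction.

Let $E_2$ be the set of $x$ lying on a wall in $B(x,2\rho)$ and accumulated by \emph{bad} points, that is, points not $s$-related to any point of the wall. Suppose $x_n\in E_2$ tend to $x$ and no two are $u$-related. Let $Z_n$ be the component through $x_n$ of its wall in $B(x,\rho)$, and let $A_n$ be a side of $Z_n$ in which bad points accumulate at $x_n$. The $Z_n$ are disjoint, and we may assume that $(Z_n,A_n)$ converges. Fix large $m\neq n$.

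If $x_n\in A_m$, take a stable continuum from $x_n$ to $\partial B(x,\rho/2)$ in the side opposite to $A_n$. It meets $Z_m$, by Lemma \ref{compact}(b), so the connected set $Z_m$ misses $\ol A_n$. Exchanging $m$ and $n$ if necessary, we thus have $x_n\notin\ol A_m$. Every $y\in A_n$ near $x_n$ now has different colours for $Z_n$ and $Z_m$. By (b), a stable continuum from $y$ to $\partial B(x,\rho/2)$ meets $Z_n\cup Z_m$. By (a), $y$ is not bad, a contradiction.
\end{proof}

\begin{lema}\label{surface}
Near a regular point $x$, the wall $Z$ coincides with $W^u(x)$ and is a topological surface.
\end{lema}

\begin{proof}
The first claim follows from expansivity. Projection along $\sim_s$ retracts a neighbourhood of $x$ into $Z$, so $Z$ is a Euclidean neighbourhood retract near $x$. Nearby points $z\in Z$ are regular. Hence $H_2(Z,Z\setminus z)=\F$, generated by the wall, and the local homology vanishes in degree $0$ and in degrees above $2$.

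Let $V$ be a small connected neighbourhood of $z$ in $Z$, null-homotopic in $Z$. Then $V\setminus z$ is connected. Otherwise we could restrict the class to one part and extend it across $z$, obtaining a second germ of wall. The sequence of the pair now gives $H_1(Z,Z\setminus z)=0$. Finally, a second countable homology 2-manifold is a surface \cite[V.16.32]{bredon}.
\end{proof}

Let $U$ be the set of points each of whose iterates $y$ lies on a wall in $B(y,\rho)$. By (W), any smaller radius gives the same set, so $U$ is compact by Lemma \ref{compact}. Each $x\in U$ lies on a wall in $B(x,\rho)$ \emph{contained in $U$}: push forward the wall at $f^{-n}x$ by (W) and take a limit. Let $S$ be the corresponding set for $f^{-1}$. Let $P$ be the finite set of singular points of $f$ and of $f^{-1}$. We may assume that $f$ fixes $P$ pointwise.

\begin{lema}\label{dual}
Every $\xi\in H^1_c(W^s(x))$ vanishes on each compact subset of $W^s(x)$. If $\xi\ne0$, then $x\in W^s(U)$.
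\end{lema}

\begin{proof}
Put $B_n=\{y:d(f^ky,f^kx)\le\kappa,\ 0\le k\le n\}$ and $W=\bigcap B_n$. After iterating, $\xi$ comes from $H^1(W,W\setminus B(x,\rho))$. By continuity of \v Cech cohomology it extends to $(B_n,B_n\setminus B(x,\rho))$ for large $n$.

Let $C_n=f^n(B_n\cap\ol B(x,\rho))$ and $V_n=B(f^nx,\rho)$. By (E2), $C_n\cap V_n$ lies in the interior of $f^nB_n$. So excision gives a class in $H^1(V_n,V_n\setminus C_n)$. It is the coboundary of a locally constant function $\chi_n:V_n\setminus C_n\to\F$. Let $Y_n=\{y\in V_n:y\sim_sf^nx\}$. The diameter of $C_n\cap Y_n$ tends to zero, and $f^n_*\xi$ is given by the coboundary of $\chi_n$ on $Y_n$. Thus $f^n_*\xi$ vanishes in $H^1(Y_n)$. This proves the first claim, since $f^n$ carries any compact subset of the leaf into $Y_n$ for large $n$.

Let $\xi\ne0$ and $0<r<\rho$. For large $n$, $\chi_n$ takes both values on $Y_n\cap\partial B(f^nx,r)$. Otherwise we could make it constant on the leaf outside $Y_n\cap B(f^nx,r)$, and $\xi$ would vanish. Suppose $f^{n_j}x\to z$. The sets $C_{n_j}$ accumulate only at points $u$-related to $z$. A subsequence of $\chi_{n_j}$ therefore converges to a colouring of $\{y\in B(z,\rho):y\not\sim_uz\}$. The two points of different colours found above subconverge to points $s$-related to $z$, so both colours occur on each $\partial B(z,r)$. Hence $z$ lies on a wall in $B(z,\rho)$, and $\omega(x)\subset U$.

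If $\omega(x)$ contains a regular point, an iterate of $x$ is $s$-related to a point of $U$. Otherwise $f^nx$ converges to a point of $P\cap U$.
\end{proof}

\section{Codimension-one laminations and their basins}\label{s.lam}

Let $p\in U$ be a fixed point. By Lemma \ref{surface}, $U\cap W^u(p)\setminus p$ is a surface, open and closed in $W^u(p)\setminus p$. We call its components the \emph{unstable cones} at $p$. The action of $f$ on this surface is free, proper and cocompact, and no component is compact. So there are finitely many cones. Each is an infinite cyclic cover of a closed surface, and has two ends, one of them at $p$. By Lemma \ref{dual} for $f^{-1}$, its intersection form vanishes. Thus each cone $\ell$ is an annulus, and $\ell\cup p$ is a plane. We may assume that $f$ preserves every cone at a point of $P$.

If $x\in U$ is regular, let $D$ be a small closed disc around $x$ in its leaf. If $x$ is singular, take one such disc in $\ell\cup x$ for each cone $\ell$. For each $D$ and small $\delta$, let $T$ be the compact set of $t\in\ol B(x,\delta)$ with $t\sim_sx$ and the following property: for every $z\in D$ there is a point $[z,t]\in U\cap\ol B(x,\rho)$ that is $s$-related to $z$ and $u$-related to $t$. This embeds $D\times T$ in $U$. We call the image a \emph{box}, and the discs $[D,t]$ its \emph{plaques}.

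\begin{lema}\label{lam}
The boxes at $x$ cover a neighbourhood of $x$ in $U$, and two of them meet only at $x$. Replacing each singular point by one copy for each cone turns $U$ into a compact lamination $L^u$ by planes. If $x\in U\setminus W^u(P)$, then $W^u(x)\subset U$.
\end{lema}

\begin{proof}
Let $y_n\to x$ in $U$. Take walls $Z_n\subset U$ through $y_n$, converging to $Z$. Each punctured disc $D\setminus x$ is contained in $Z$ or disjoint from it, and near $x$ the wall $Z$ is a union of discs $D$. By Lemma \ref{compact}(a), $y_n$ lies in a box for large $n$. Suppose two boxes share a point other than $x$. It is $s$-related to $x$, it is regular, and it is the only common point of two plaques. This contradicts Lemma \ref{surface}.

If $x\in U\setminus W^u(P)$, its backward orbit accumulates at a regular point $z$. A loop in the leaf of $L^u$ through $x$ has a backward iterate inside a plaque near $z$. So this noncompact leaf is a plane. Similarly, any $y\in W^u(x)$ has an iterate $f^{-n}y$ near $z$, which is $s$-related to a point of the plaque of $f^{-n}x$. It is also $u$-related to that point, and so equals it.
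\end{proof}

We now order the plaques. Shrink $T$ so that the plaques meet a small ball around $x$ in walls $Z_t$. By Lemma \ref{compact}(b), we can label their sides so that all $Z_t$ give the same colours to the points of a fixed sphere $\partial B(x,r)$ that are $s$-related to $x$. Write $t<t'$ if $t'\in A_t^+$.

Let $C_t^\pm\subset A_t^\pm\cup\{t\}$ be stable continua from $t$ to that sphere. If $t<t'$, then $C^-_{t'}$ meets $Z_t$, necessarily at $t$, so $t\in A^-_{t'}$. The converse is symmetric. If also $t'<t''$, then $C_{t'}^-$ misses $Z_{t''}$, so $t<t''$. This is a linear order with open rays, and it therefore induces the topology of the compact set $T$. Shrink the box to lie well inside the ball. Then each plaque lies on one side of every other $Z_t$. By Lemma \ref{compact}, the orders of overlapping boxes agree locally, up to reversal.

A \emph{jump} is a pair of consecutive plaques. A side of a leaf is \emph{exposed} if no plaques accumulate on it from that side. The exposed sides form a disjoint union of planes $\partial L^u$.

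A sequence going to infinity in $\partial L^u$ has a subsequence lying in distinct plaques of one box and converging monotonically. Its terms lie at jumps whose lengths tend to zero. So, outside a compact set, crossing the jump along $\sim_s$ defines a proper fixed-point-free involution $\sigma$ of $\partial L^u$, with $d(x,\sigma x)\to0$ at infinity. A plane has one end, so $\sigma$ pairs each exposed side with an \emph{associated} side. Only finitely many sides are \emph{self-associated}, since a plane has no free involution.

\emph{If $M$ is orientable, no side is self-associated.} Indeed, orient each exposed side as the boundary of the region it faces. Then $\sigma$ reverses orientation, whereas a free involution of the end of a plane preserves it.

Define $L^s$ from $S$ in the same way, and put
$$L=L^u\sqcup L^s,\qquad\Omega_U=W^s(U)\setminus S,\qquad\Omega_S=W^u(S)\setminus U.$$

\begin{prop}\label{basin}
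We have $U\cap S\subset P$ and $W^s(S)\subset S\cup W^s(U)$. The set $\Omega_U$ is open. Each of its points has a neighbourhood $V$ and a continuous map $\pi:V\to L^u$ such that, for some $n$, $f^ny\sim_sf^n\pi(y)$ for all $y\in V$.
\end{prop}

\begin{proof}
By Lemma \ref{cross} for $f^{-1}$, a point of $S$ locally separates its unstable leaf. So it is not a regular point of $U$. Outside $W^s(P)$, the remaining claims follow from Lemma \ref{lam} for $f^{-1}$ and from the projection near regular points.

Let $p\in P$ and let $B$ be a small ball around $p$. For an unstable cone $\ell$ at $p$, with disc $D$, let $E_\ell$ be the set of $y\in B$ that are $s$-related to some $z\in D\setminus p$. The forward orbit of $z$ meets a fixed compact subset of $\ell$, consisting of regular points. By (E2), if $B$ is small, the orbit of $y$ is then inside the neighbourhood where the projection to $\ell$ is defined. Pulling back shows that $E_\ell$ is open. It is also a closed subset of $\{y\in B:y\not\sim_sp\}$.

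The frontier of $\ol E_\ell$ in $B$ is therefore empty or a wall for $f^{-1}$. Its germ at $p$ is invariant, so after shrinking $B$ it lies in $S$. Define $E_m$ symmetrically for the stable cones $m$ at $p$. Away from $p$, the frontier of each $\ol E_\ell$ lies in $\bigcup E_m$, and vice versa. Since $B\setminus p$ is connected, the sets $\ol E_\ell$ and $\ol E_m$ cover it.

Now let $y\in B\setminus S$ with $y\sim_sp$. If $y\in\ol E_m$, it is both $u$-related and $s$-related to a point of $m\cup p$, which is impossible. So $y$ is interior to some $\ol E_\ell$. Thus $p\in U$, and the projection to $\ell\cup p$ is defined near $y$.
\end{proof}

\begin{prop}\label{acyclic}
Let $X=M\setminus(S\cup\Omega_U)$. Then $H_c^*(R^s\cap(X\times X))=0$ and $H^*_c(X)=0$, and the same holds for the lifts to $\wM$. So, both in $M$ and in $\wM$, the inclusion $\Omega_U\subset M\setminus S$ is a homology isomorphism.
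\end{prop}

\begin{proof}
By Proposition \ref{basin}, $X$ is locally closed and is a union of stable leaves. Such a leaf has $H^0_c=0$, and $H_c^1=0$ by Lemma \ref{dual}. It has dimension at most two, and the support of a nonzero class in $H_2^{BM}$ would lie in $S$. So all its groups $H^k_c$ vanish. The Leray spectral sequence of the first projection gives $H_c^*(R^s\cap(X\times X))=0$. The involution $(x,y)\mapsto(y,x)$ of this space has fixed set $X$. Now apply Theorem \ref{smith} and Alexander duality. The proof in $\wM$ is identical.
\end{proof}

If $S=\emptyset$, then $X$ is compact, and hence empty. So $f^nM$ converges uniformly to $U$, which means $U=M$. Then $L^u=M$, and Lemma \ref{cross} shows that no side is exposed. Thus \emph{either $U$ and $S$ are both nonempty, or $M$ is foliated by planes.}

\section{The prime decomposition}\label{s.prime}

In this section we assume that no side of $L$ is self-associated.

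By the Schoenflies theorem, we can redefine $\sigma$ inside finitely many discs so that it becomes an involution of all of $\partial L$. Put
$$Q=L\sqcup\big(\partial L\times(0,1)\big)/\big((x,\tau)\sim(\sigma x,1-\tau)\big).$$
Around $x\in L$ take an open box $D\times T$, with $T$ an order interval, so small that $\sigma$ is unmodified at all its jumps. On an exposed side of the plaque of $x$, we let $T$ end at that plaque. Insert the corresponding interval in each jump of $T$, and attach the part $\tau<1/3$ at each extreme point. The result $\widehat T$ is a separable linear continuum without endpoints, so it is an open interval.

The charts $D\times\widehat T$ and the added copies of $\R^2\times(0,1)$ are compatible, because the transverse orders are. Distinct points have disjoint small charts. Finitely many relatively compact charts cover $L$, and they omit only a compact part of $Q\setminus L$. So $Q$ is a closed 3-manifold foliated by planes. Its components $Q_1,\dots,Q_k$ have fundamental group $\Z^3$, by Theorem \ref{planes}.

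Every neighbourhood of $L$ contains the complement $Q^0$ of finitely many disjoint tame balls in $Q\setminus L$, and $\pi_1(Q_i^0)=\pi_1(Q_i)$. The natural map $L\to M$ extends to a map $\beta:Q^0\to M$ on such a neighbourhood. Any two extensions are homotopic near $L$.

\begin{lema}\label{loops}
Every loop in $M\setminus S$ or in $M\setminus U$ has an iterate freely homotopic to the image under $\beta$ of a loop in $Q^0$.
\end{lema}

\begin{proof}
By Proposition \ref{acyclic}, each component of the lift of $M\setminus S$ contains exactly one component of the lift of $\Omega_U$. So a loop in $M\setminus S$ is freely homotopic in $M$ to a loop $\gamma$ in $\Omega_U$. Cut $\gamma$ into arcs on which projections $\pi$ as in Proposition \ref{basin} are defined. Move the division points off the meagre set $W^s(P)$.

For large $n$, the arcs of $f^n\gamma$ are uniformly close to paths in $L^u$, whose consecutive endpoints are $s$-related and close in $M$. These endpoints are also close in $L^u$, since $s$-related points in different boxes at a singular point $p$ belong to $W^s(p)$. Join them by short arcs in $Q^0$. The image of the resulting loop under $\beta$ is uniformly close to $f^n\gamma$. The case of $M\setminus U$ is symmetric.
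\end{proof}

\begin{prop}\label{prime}
Suppose also that $M$ contains no two-sided projective plane. Then $\beta$ is injective on each $\pi_1(Q_i)$, and $M$ is as in Theorem \ref{main}(5).
\end{prop}

\begin{proof}
We use standard 3-manifold topology \cite{hempel} and the Poincar\'e conjecture \cite{MT}. Let $Y$ be obtained from $Q$ by identifying the finitely many distinct points of $L$ that have equal images in $M$. Both $Y$ and $M$ are compact polyhedra containing $U\cup S$. So there is a compact 3-dimensional submanifold $N\subset M$, which is a neighbourhood of $U\cup S$, and a map $\alpha:N\to Y$ extending the identity of $U\cup S$. For small $Q^0$, we have $\beta(Q^0)\subset N$, and $\alpha\beta$ is homotopic to the natural map. There are maps $r_j:Y\to Q_j$ that are homotopic to the identity on $Q_j$ and constant on the other $Q_i$. Thus $r_j\alpha\beta$ induces the identity on $\pi_1(Q_j)$ and kills $\pi_1(Q_i)$ for $i\ne j$.

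So $\beta_*\pi_1(Q_i)\cong\Z^3$ is a retract of the fundamental group of a component of $N$. By Kurosh's theorem it is conjugate into $\pi_1(J_i)$, for a prime summand $J_i$. There are no two-sided projective planes, so $J_i$ is irreducible and aspherical. Its cover with group $\Z^3$ has $H_3\ne0$, so $J_i$ is closed and $\Z^3$ has finite index. The kernel of the retraction on $\pi_1(J_i)$ is then finite, and hence trivial. Therefore $J_i=\T^3$. The maps $r_j$ show that the $J_i$ are distinct summands. They give $k$ disjoint punctured tori in $M$, which proves the injectivity.

Write $M$ as a sum of at least $k$ tori and a manifold $M_0$ with no torus summand. The retraction $\phi:\pi_1(M)\to\pi_1(M_0)$ kills each $\beta_*\pi_1(Q_i)$. Its kernel is normally generated by the free factors isomorphic to $\Z^3$, so it is $f$-invariant. By Lemma \ref{loops}, $\phi$ kills all loops in $M\setminus U$ and in $M\setminus S$. These two open sets cover the complement of a finite set. By van Kampen's theorem, $\phi$ factors through a free group. Since $\phi$ has a section, $\pi_1(M_0)$ is free, and $M_0$ is $S^3$ or a sum of handles.

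If $U$ and $S$ are both nonempty, then $k\ge2$. Otherwise $\pi_1(M)=\Z^3$, and $M=\T^3$.
\end{proof}

\section{Projective planes -- Proof of Theorem \ref{rp2}}\label{s.rp2}

Now $M$ is arbitrary. We work in $\wM$ and keep the names $U,S,L,\Omega_U,\Omega_S$ for the lifts. Proposition \ref{prime} applies to the orientation cover of $M$.

It follows that a leaf of $L$ meets each small box in at most one plaque. Otherwise a path in the leaf, closed up by a short transversal, would give a loop in some $Q_i$ that is killed by $\beta$. It would be null-homotopic, so a transversal in the universal cover of $Q_i$ would meet a leaf twice, contrary to Theorem \ref{planes}. Thus the leaves are properly embedded planes, and each separates $\wM$.

A leaf also meets only one of the small boxes at a singular point $p$, apart from $p$ itself. Indeed, for cones $\ell\ne\ell'$, the noncentral plaques of the first box cannot cross $\ell'$. So the plane $\ell\cup p$ separates them from the second box. Consequently the leaves are uniformly locally contractible subsets of $\wM$. By expansivity, a stable leaf meets a leaf of $L^u$ at most once.

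\begin{lema}\label{gap}
Let $O$ be a component of $\wM\setminus(U\cup S)$. Its frontier consists of one pair $\ell_\pm$ of associated sides of $L^u$ and one pair $m_\pm$ of associated sides of $L^s$. Near each point of $O\cap\Omega_U$, the map $\pi$ of Proposition \ref{basin} can be taken with values in $\ell_+$ or in $\ell_-$. The same holds for $O\cap\Omega_S$ and $m_\pm$.
\end{lema}

\begin{proof}
Each exposed side faces a single component. Associated sides face the same one, as is seen at a short jump away from the singular points.

Let $y\in O\cap\Omega_U$. For large $n$, take a box around $f^n\pi(y)$. The plaques having $f^ny$ on their positive side form an open and closed initial segment. So, going from $f^n\pi(y)$ towards $f^ny$, there is a last plaque. It has an exposed side facing $f^ny$, at a distance that tends to zero locally uniformly in $y$. We may project to this plaque instead.

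If two such nearby sides in a box face $f^ny$, they are associated. Hence the pair of sides obtained by pulling back by $f^{-n}$ is independent of large $n$, and is locally constant in $y$. It is independent of $\pi$ on the dense set of points whose stable leaves contain no singular point, as in Lemma \ref{loops}, and hence everywhere. By Proposition \ref{acyclic}, $O\cap\Omega_U\subset O$ is a homology isomorphism. So $O\cap\Omega_U$ is nonempty and connected, and exactly one pair arises.

Every side of $L^u$ facing $O$ arises in this way, from points close to its regular points. The same argument applies to $L^s$. A point of $O$ close to a regular point faces a nearby exposed side, and the four planes are closed, so they exhaust the frontier.
\end{proof}

\begin{prop}\label{noself}
No exposed side in $M$ is self-associated.
\end{prop}

Suppose one is. We first describe the corresponding region, and then derive a contradiction.

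\subsection*{The invariant region}
By symmetry, assume that the side belongs to $L^u$. It lifts to associated sides $\ell_+$ and $\ell_-=\theta\ell_+$, where $\theta$ is a deck transformation. Leaves have trivial stabilizers, so $\theta^2=1$. Also $\theta\ne1$, since the orientation cover has no self-associated side. The region $O$ faced by $\ell_\pm$ is $\theta$-invariant, and $\theta$ exchanges $m_+$ and $m_-$. Put
$$\ell=\ell_+\cup\ell_-,\qquad m=m_+\cup m_-,\qquad O'=O\cap\Omega_S.$$

There are finitely many self-associated sides in $M$. So a power of $f$ has a lift, again called $f$, which preserves the four planes. It commutes with $\theta$. Each plane contains exactly one fixed point. For instance, if $x\in\ell_+$ then $d(f^{-n}x,f^{-n+1}x)\to0$, so the projection of $x$ lies in the unstable leaf of one of the finitely many fixed points in $M$. Distinct planes can meet only at these points. Hence $\ell_+\cap\ell_-=m_+\cap m_-=\emptyset$, and after relabelling there are two cases:
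\begin{itemize}
\item the \emph{separated} case, $\ell\cap m=\emptyset$;
\item the \emph{pinched} case, $\ell\cap m=\{p,\theta p\}$ with $p\in\ell_+\cap m_+$.
\end{itemize}

Let $p$ be the fixed point of $\ell_+$, and let $B'\subset B$ be small balls around it, with $B'$ much smaller. Between them, $\ell\cup m$ contains an open disc, or in the pinched case two open discs joined at $p$. By Alexander duality, at most two, respectively three, components of $B\setminus(\ell\cup m)$ meet $B'$. So $O\cap B'$ lies in one component of $O\cap B$. Duality also gives
\begin{equation}\label{rank}
\operatorname{rank}\big(H_1(O\cap B')\to H_1(O\cap B)\big)\le1.
\end{equation}

We claim:
\begin{enumerate}
\item[(N)] Each point of $\ol O$ close enough to $\ell$ is $s$-related to a nearby point of $\ell$. The same holds for $m$ and $\sim_u$.
\end{enumerate}
Near regular points this is the definition. Near a singular $p$, the component just found meets $E_{\ell_+}$ and misses the frontier of its closure, which lies in $S$. Far out in $\ell$, the set $\ol O$ lies between two very close plaques. By Lemma \ref{compact}(b), a stable continuum of fixed size starting there crosses one of them. This proves (N), and shows that $m$ stays away from the far part of $\ell$. By (N) and expansivity, $W^u(p)\cap O=\emptyset$.

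Using $f$, extend $\sigma$ to a homeomorphism $\ell_+\to\ell_-$ commuting with $f$. Then $\sigma x\in W^s(x)$ for $x\ne p$. The involution $\theta\sigma$ of $\ell_+$ fixes only $p$. By Ker\'ekj\'art\'o's theorem, we may identify $\ell_+$ with $\R^2$ so that $\theta\sigma=-I$. Do the same for $m_+$.

For $y\in O'$, let $s(y)\in m_+=\R^2$ be the point $x$ such that $W^u(y)$ contains $x$ or $\sigma x$. By Lemma \ref{gap}, $s$ is continuous, and $s(\theta y)=-s(y)$. By (N) it extends continuously to a neighbourhood of $m$ in $\ol O$. Define $u$, with values in $\ell_+$, symmetrically.

Take a large round disc $D_0\subset m_+$ centred at $0$. We define
$$j:(\R^2\times[-1,1])\setminus\{0\}\to\ol O,\qquad j(-v)=\theta j(v).$$
Put $j(x,1)=x$ and $j(x,-1)=\sigma x$. For $x\notin\operatorname{int}D_0$, let $j(x,\cdot)$ be the short geodesic between these points, \emph{retracted into $\ol O$}. This means that we apply a neighbourhood retraction onto $m_+$ to the part beyond $m_+$, and its $\theta$-conjugate to the part beyond $m_-$. By uniform local contractibility, the retraction moves points near $m_+$ uniformly little. On $D_0\times[-1,1]$, first project radially to the boundary. The restriction of $j$ to this boundary is the \emph{characteristic sphere} of $m$. The same construction applies to $\ell$.

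The space $\ol O\setminus(\ell\cap m)$ is a homology manifold with boundary \cite{wilder}: $H_*(V,V\cap O)=0$ for each of its open subsets $V$. By K\"unneth and Mayer--Vietoris, the same holds for open subsets of products. So chains in this space, or chains of pairs, can be \emph{pushed into $O$} in one or both coordinates, by homologies supported arbitrarily near them.

\subsection*{Pairs of points}
Let
$$\iota(y,z)=(\theta z,\theta y),\qquad \mathcal P=(\wM\times\wM)/\iota,$$
and let $\Delta\subset\mathcal P$ be the image of the diagonal. Near $\Delta$ the action is free, so $\mathcal P$ is a 6-manifold there. Thus a 3-chain $\Gamma$ with boundary off $\Delta$ has an intersection number $\Gamma\cdot\Delta\in\F$.

The map $(y,z)\mapsto\{y,\theta z\}$ identifies $\mathcal P$ with the symmetric square of $\wM$. A noncompact simply connected 3-manifold is homotopy equivalent to a wedge of 2-spheres, whose symmetric square has only even-dimensional cells. Therefore
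\begin{equation}\label{sym}
H_3(\mathcal P)=0,\qquad H_2(\wM)\cong H_2(\mathcal P)\ \text{ by }\ \Sigma\mapsto\{y\}\times\Sigma.
\end{equation}
On $\mathcal P'=(O'\times O')/\iota$ we have the map $\Psi(y,z)=s(y)-s(z)\in\R^2$.

\begin{lema}\label{model}
In the separated case:
\begin{enumerate}
\item[(a)] $H_2(O)$ and $H_2(O/\theta)$ have dimension at most one, and either characteristic sphere spans $H_2(\ol O)=H_2(O)$.
\item[(b)] If $\Gamma$ is a 3-chain in $\mathcal P'$ and $\Psi\ne0$ on $\partial\Gamma$, then $\Gamma\cdot\Delta=0$.
\item[(c)] A 2-cycle in $\mathcal P'$ on which $\Psi\neq0$ is homologous in $\mathcal P\setminus\Delta$ to $\{y_1\}\times\Sigma'$, where $y_1\in m_+$ and $\Sigma'$ is a cycle in $O$, possibly zero.
\end{enumerate}
\end{lema}

\begin{proof}
Let $C\subset O'$ be compact and $\theta$-invariant, and let $\eps>0$. Take an open round disc $D\supset s(C)$ centred at $0$, and put $K=(D\times[-1,1])\setminus\{0\}$, with the involution $-I$. Choose a continuous $h:\ol O\to[-1,1]$ with $h\theta=-h$ and $h=1$ near $D_0$. For large $n$ define equivariant maps $q_n:C\to K$ and $j_n:K\to O'\cup m$ by
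$$q_n(y)=(s(y),h(f^{-n}y)),\qquad j_n(x,t)=f^nj(f^{-n}x,t).$$
The set $f^{-n}C$ is close to $m$, so $f^{-n}y$ is close to $f^{-n}j_nq_n(y)$. Join these points by a retracted geodesic and apply $f^n$. This gives an equivariant homotopy from the inclusion of $C$ to $j_nq_n$. Now $f^n$ uniformly shrinks both $D_0$ and the plaques of $m_+$. So for large $n$ the homotopy changes $s$ by less than $\eps$, and $|s(j_n(x,t))-x|<\eps$ on $K$.

By Proposition \ref{acyclic} and Theorem \ref{smith}, $O'\subset O$ and $O'/\theta\subset O/\theta$ are homology isomorphisms. Since $K\simeq S^2$ and $K/{\pm}\simeq\R P^2$, we obtain (a). For $\ell$, reverse time.

Let $\mathcal K=(K\times K)/\iota$, with $\Psi((x,t),(x',t'))=x-x'$. It has the homotopy type of the symmetric square of $S^2$, which is $\mathbb CP^2$. It is an open subset of a product $\R^2\times Y$ in which $\Psi$ is the first projection. Hence
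$$H_3(\mathcal K,\{\Psi\ne0\})\cong H_1(\Psi^{-1}(0)).$$
The set $\Psi^{-1}(0)$ is the quotient of
$$(D\times[-1,1]^2)\setminus\{x=0,\ tt'=0\}$$
by $(x,t,t')\mapsto(-x,-t',-t)$. The removed set has codimension three, and the involution has fixed points, so the quotient is simply connected. Moreover $\Psi$ is a fibre bundle over a small punctured disc. For small $\eps$ we conclude that
$$H_3(\mathcal K,\{|\Psi|>3\eps\})=0.$$

In (b), choose $C$ to carry $\Gamma$ and $\eps$ so that $|\Psi|>3\eps$ on $\partial\Gamma$. The homotopy keeps $\partial\Gamma$ off $\Delta$. The chain $(q_n\times q_n)\Gamma$ is homologous, relative to its boundary, to a chain in $\{|\Psi|>3\eps\}$. The map $j_n\times j_n$ sends that set off $\Delta$. This proves (b).

For (c), $H_2(\{|\Psi|>3\eps\})$ injects into $H_2(\mathcal K)=\F$. The nonzero class is represented by $\{(x_1,1)\}\times\partial(D'\times[-1,1])$, with $D'$ a small disc around $0$ and $x_1$ well outside it. Apply the same homotopy and $j_n\times j_n$, and push the sphere into $O$.
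\end{proof}

We return to both cases. Put $R=(R^u\cap(O\times O))/\iota$ and $R'=(R^u\cap(O'\times O'))/\iota$, with the topology of $R^u$. The action of $\iota$ on these pairs is free. The complement of $R'$ in $R$ is the quotient of an open and closed part of the acyclic space in Proposition \ref{acyclic} for $f^{-1}$. By Theorem \ref{smith},
\begin{equation}\label{iso}
H_c^*(R')\longrightarrow H_c^*(R)\quad\text{is an isomorphism.}
\end{equation}
We also have:
\begin{enumerate}
\item[(Z)] Every relatively compact open $V\subset R'$ equals $\mathcal N\cap\Psi^{-1}(0)$, for some open $\mathcal N\subset\mathcal P'$ that is a manifold.
\end{enumerate}
Indeed, $\Psi=0$ on $R'$. If $(y,z)\in R'$, the projections of Lemma \ref{gap} near $y$ and $z$ can be taken into the same plane. If $s(y)\neq0$, use $\sigma$; if $s(y)=0$, the leaf meets only one of $m_\pm$. So nearby pairs with $\Psi=0$ are nearby points of $R'$.

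Let $\mathcal T\subset\mathcal P$ consist of the pairs in $O\times O$ at distance less than $\rho$. Let $\mathcal G\subset\mathcal T$ be the open set of pairs that are not $u$-related. Then $\mathcal T\setminus\mathcal G$ is open in $R$. By Alexander duality, a $k$-chain $\Gamma$ in $\mathcal T$ with boundary in $\mathcal G$ defines a class $[\Gamma]\in H_c^{6-k}(R)$. If $\Gamma$ lies in $\mathcal P'$, this class is defined in $H_c^{6-k}(R')$.

\begin{proof}[Proof of Proposition \ref{noself}]
Use the map $j$ and the disc $D_0$ for $\ell$. Let $c_0$ be the image in $\mathcal P$ of the sphere
$$\{(x,j(x,t)):(x,t)\in\partial(D_0\times[-1,1])\}\subset\ell_+\times\ol O.$$
The bottom disc $\{(x,\sigma x)\}$ cancels modulo two, because $\iota$ identifies the pairs for $x$ and $-x$. What remains consists of pairs at distance much less than $\rho$. Sliding the two points towards each other along the arcs $j(x,\cdot)$ gives a homology, through such pairs, from $c_0$ to a cycle in $\Delta$. Note also that no pair in $\ell_+\times(O\cup\ell_-)$ is $u$-related.

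\smallskip\noindent\emph{The pinched case.}
Remove from the top disc of $c_0$ the inside of a small circle $\gamma\subset\ell_+\cap B'$ around $p$. Push the second coordinate off $\ell_+$. Then push both coordinates into $O$ by a much smaller amount. We get a 2-chain $c$ in $\mathcal G$, whose boundary consists of pairs near $\gamma$.

By (N), both $u$ and $s$ are defined on $\ol O\cap B$. They do not vanish on $O\cap B$, and $s=0$ on $\ell_+\cap B$. Their winding numbers modulo two are nonzero on the image in \eqref{rank}, as one sees by pushing small circles of $\ell_+$ and of $m_+$ into $O$. So they agree on this image. Along $\partial c$ we have $|s(y)|<|s(z)|$, and $u(z)$ has odd winding number. Hence \emph{$\Psi$ has odd winding number along $\partial c$.}

Modulo pairs near $\gamma$, the chain $c$ is homologous in $\mathcal T$ to a chain in the diagonal $O/\theta$. This chain can be moved into $O'/\theta$, since $H_*(O/\theta,O'/\theta)=0$. We obtain a 2-chain $\Gamma$ in $\mathcal T\cap\mathcal P'$, made of diagonal pairs and pairs near $\gamma$, such that $c+\Gamma$ bounds in $\mathcal T$. Thus $[\Gamma]=0$ in $H^4_c(R)$. By \eqref{iso}, $[\Gamma]=0$ in $H_c^4(R')$.

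For $V$ and $\mathcal N$ as in (Z), $\Psi$ induces a map
$$H_c^4(V)=H_2(\mathcal N,\mathcal N\setminus V)\to H_2(\R^2,\R^2\setminus0)=\F.$$
These maps are compatible, and define a functional on $H^4_c(R')$. All zeros of $\Psi$ on $\Gamma$ are $u$-related pairs. So the value of the functional on $[\Gamma]$ is the winding number of $\Psi$ along $\partial\Gamma=\partial c$, which is odd. This is a contradiction.

\smallskip\noindent\emph{The separated case.}
Now all of $c_0$ can be pushed, first into $\ell_+\times(O\cup\ell_-)$ and then into $\mathcal G$. Call the resulting cycle $c$. Contracting $\ell_+$ to a point $y_0$ shows that
\begin{equation}\label{first}
c\sim\{y_0\}\times\Sigma\quad\text{in }\mathcal P\setminus\Delta,
\end{equation}
where $\Sigma$ is the characteristic sphere of $\ell$ pushed into $O$.

For small $\eta$, the $\eta$-neighbourhood of $\ell$ in $\ol O$ stays away from $m$ and has compact frontier. So some closed surface in $O$ separates $\ell$ from $m$ in $\ol O$. By Lemma \ref{model}(a), it is homologous to $\Sigma$ in $O$. Hence every path in $\ol O$ from $\ell$ to $m$ has odd intersection with $\Sigma$. As $\ell_+$ and $m_+$ are unbounded, $\Sigma\ne0$ in $H_2(\wM)$.

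As before, $c$ is homologous in $\mathcal T$ to a cycle $b$ in the diagonal $O'/\theta$. By \eqref{iso}, $[b]=0$ in $H^4_c(R')$, and therefore in $H^4_c(V)$ for some $V$ as in (Z). So $b$ is homologous in $\mathcal N$ to a cycle on which $\Psi\ne0$. Choose $n$ large, and then $\mathcal N$ small, so that $(f\times f)^{-n}\mathcal N\subset\mathcal T$. By Lemma \ref{model}(a), $f^{-n}b$ is homologous to $b$ in $O/\theta$. We obtain a cycle $c'$ in $\mathcal G\cap\mathcal P'$ on which $\Psi\ne0$, and a 3-chain $\Gamma$ in $\mathcal T$ with $\partial\Gamma=c+c'$.

The number $\Gamma\cdot\Delta$ depends only on $[\Gamma]\in H^3_c(R)$: it is found by restricting this class to the diagonal and evaluating on the fundamental class. By \eqref{iso} and (Z), $[\Gamma]$ is also represented by a chain in $\mathcal P'$ with $\Psi\neq0$ on its boundary. So $\Gamma\cdot\Delta=0$, by Lemma \ref{model}(b).

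Apply Lemma \ref{model}(c) to $c'$. By \eqref{sym} and \eqref{first}, $\Sigma'$ is homologous to $\Sigma$ in $\wM$. It is thus nonzero in $H_2(O)$, and so homologous to $\Sigma$ in $O$. Hence
\begin{equation}\label{second}
c'\sim\{y_1\}\times\Sigma\quad\text{in }\mathcal P\setminus\Delta,\qquad y_1\in m_+.
\end{equation}
Let $a$ be a path in $\ol O$ from $y_0$ to $y_1$. The chain $\Gamma$, the homologies \eqref{first} and \eqref{second}, and $a\times\Sigma$ add up to a 3-cycle in $\mathcal P$. Its intersection number with $\Delta$ is $a\cdot\Sigma=1$. This contradicts $H_3(\mathcal P)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rp2}]
We may assume that $M$ is connected. By Proposition \ref{noself}, the manifold $Q$ and Lemma \ref{loops} are available for $M$ itself. Proposition \ref{prime} for the orientation cover shows that $\beta$ is injective on a subgroup of index at most two in each $\pi_1(Q_i)=\Z^3$. So it is injective on $\pi_1(Q_i)$. By Lemma \ref{loops}, no loop in $M\setminus U$ or $M\setminus S$ has order two in $\pi_1(M)$.

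The components of $\wM\setminus U$ and $\wM\setminus S$ cover the simply connected manifold $\wM\setminus(U\cap S)$. So their nerve is a bipartite tree. A deck transformation of order two would fix a vertex, and would give such a loop. Hence $\pi_1(M)$ has no element of order two. But the nontrivial loop of a two-sided projective plane reverses the orientation of $M$, and so has order two.
\end{proof}

\section{Examples -- Proof of Theorem \ref{main}}\label{s.ex}

The implication (4)$\Rightarrow$(3) is immediate, (3)$\Rightarrow$(2) is Ma\~n\'e's theorem, and (2)$\Rightarrow$(1) is classical. Theorem \ref{rp2} and Propositions \ref{noself} and \ref{prime} give (1)$\Rightarrow$(5). It remains to prove (5)$\Rightarrow$(4). For $\T^3$, take the product of an Anosov automorphism with a circle diffeomorphism having a hyperbolic sink at $0$. So let $k\ge2$.

\subsection*{The pieces}
We use Smale's DA construction. Let $A$ be a power of the companion matrix of $t^3+t-1$, with as many fixed points as we need. In suitable coordinates, $A$ multiplies $x_1$ by $\lambda^{-2}<1$, and acts on $(x_2,x_3)$ as $\lambda$ times a rotation of angle $\omega$.

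Near each of a prescribed number of fixed points, replace the first component by $\mu(|x|)x_1$. Here $\mu$ is smooth, equals $\lambda$ near $0$ and $\lambda^{-2}$ outside a small interval, satisfies $-\mu(r)<r\mu'(r)\le0$, and has $\mu'<0$ where $\mu=1$. This gives a diffeomorphism of $\T^3$ that preserves the direction $e_1$ and expands the quotient bundle by $\lambda$.

The chosen points are sources. The basin of each contains the ball $\{\mu>1\}$ and the local plane $x_1=0$. Outside these sets the derivative along $e_1$ is less than $1$. So the complement of the basins is a hyperbolic attracting set with stable bundle $\R e_1$. Each basin is a copy of $\R^3$, on which the invariant line field is $\R e_1$ and the map is $\lambda\operatorname{Rot}_1(\omega)$. Here $\operatorname{Rot}_i$ denotes rotation about $e_i$.

Call this a \emph{positive} piece. A \emph{negative} piece carries the inverse map, written in coordinates in which the distinguished direction is $e_2$.

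\subsection*{The gluing}
For $x\in S^2$, $r>0$ and a large constant $C$, define diffeomorphisms $\R^3\setminus0\to S^2\times\R$ by
\begin{align*}
\Phi_+(rx)&=\big(\operatorname{Rot}_1(Cx_1-\omega\log_\lambda r)\,x,\ C\log r\big),\\
\Phi_-(rx)&=\big(\operatorname{Rot}_2(-Cx_2-\omega\log_\lambda r)\,x,\ -C\log r\big).
\end{align*}
They conjugate the source of a positive piece and the sink of a negative piece to the same translation, by $C\log\lambda$. They carry $\R e_1$ and $\R e_2$ to translation-invariant line fields $E_1$ and $E_2$. Differentiating shows that $E_i$ is spanned by
$$\big((1-x_i^2)\,e_i\times x,\ x_i\big)+O(1/C),\qquad i=1,2.$$
The two leading terms are everywhere independent. If $x_3\ne0$, their first components already are. If $x_3=0$, they are $(x_2^3e_3,x_1)$ and $(-x_1^3e_3,x_2)$, with determinant $x_1^4+x_2^4>0$. So $E_1\cap E_2=0$ for large $C$.

Take a connected bipartite multigraph with $k$ vertices and $k-1+r$ edges. Place positive pieces at the vertices of one class and negative pieces at the others, with one source or sink for each incident edge. Delete these points, and identify the punctured basins along each edge by $\Phi_-^{-1}\Phi_+$. We obtain a diffeomorphism $g$ of a connected sum of $k$ tori and $r$ handles.

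On any edge we may precompose $\Phi_+$ with the reflection $x_1\mapsto-x_1$. It commutes with the dynamics and preserves the line field. So each handle can be made twisted or untwisted at will, and every manifold $M$ in (5) with $k\geq 2$ is obtained.

\subsection*{The extension}
On each cylinder $S^2\times\R$, choose a translation-invariant vector field $\xi$ transverse to $E_1\oplus E_2$. Choose also a compactly supported smooth $\varphi\geq0$ that is positive on a fundamental domain. Let $\nu>0$ be a smooth function on $M$, equal to $1/2$ near the attracting sets and to $2$ near the repelling sets.

On $M\times\R/2\pi\Z$, let $G$ be the time-one map of $\sin\tau\cdot\varphi\xi$, followed by that of $\log\nu\cdot\sin\tau\,\partial_\tau$, followed by $g\times\mathrm{id}$. Along $M\times\{0\}$,
$$DG(v,\tau)=\big(Dg(v+\tau\varphi\xi),\ \nu\tau\big).$$
This is hyperbolic over the attracting and repelling sets. At a point $x$ of a cylinder, the vector $(v,\tau)$ has bounded forward orbit exactly when $v+\tau a\xi\in E_1$. It has bounded backward orbit exactly when $v-\tau b\xi\in E_2$. Here $a$ and $b$ are finite sums, with positive weights, of the values $\varphi(g^nx)$ for $n\ge0$ and for $n<0$ respectively. Since $a+b>0$, these two planes are complementary.

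A linear bundle automorphism over a compact base is hyperbolic if its forward-bounded and backward-bounded subspaces are complementary in each fibre \cite{SS,mane}. So $M\times\{0\}$ is a hyperbolic set of $G$. \qed

\end{document}
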